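\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\widehat\varphi}
\newcommand{\hf}{H_{\rm f}}
\newcommand{\pf}{P_{\rm f}}
\newcommand{\hs}{H_{\rm s}}
\newcommand{\ps}{P_{\rm s}}
\newcommand{\bs}{B_{\rm s}}
\newcommand{\he}{H_{\rm eff}}
\newcommand{\ax}{A_{\rm ex}}
\newcommand{\bx}{B_{\rm ex}}
\newcommand{\px}{\phi_{\rm ex}}
\newcommand{\pmx}{p_{\max}}
\newcommand{\fld}{F_{\rm LD}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

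\title{Radiation reaction and spin precession\\ for the Pauli--Fierz Hamiltonian with massless photons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Pauli--Fierz electron, with spin and without infrared cutoff, in external potentials varying on the scale $\e^{-1}$, over times of order $\e^{-1}$. The charge is small but independent of $\e$. We derive the Lorentz--Dirac force: for an unpolarized wave packet, expectations of smooth functions of the position agree with those of a classical ensemble subject to radiation reaction, with an error of smaller order than the effect of this force. We also derive the equation for the spin precession, and show that the nonperturbative $g$-factor has an infrared limit which governs the precession of the massless model.
\end{abstract}

\section{Introduction and main results}

An electron in weak external fields should move under the Lorentz force, with a renormalized dispersion relation. Its spin should precess with an anomalous $g$-factor. One order higher in the field strength it should be damped by its own radiation, as prescribed by the Lorentz--Dirac equation \cite{Di}. Hiroshima and Spohn \cite{HS} proved the two-fold degeneracy of the ground state at fixed total momentum as the spectral input for the adiabatic theory of \cite{PST}, which accounts for the first two effects. Both papers need a spectral gap, produced by a photon mass or an infrared cutoff. The gap suppresses radiation to all orders in the adiabatic parameter and thereby removes the third effect. For physical photons there is no gap, and a moving electron has no ground state in Fock space \cite{HH}. In this paper we keep the photons massless and derive the radiation reaction and the spin precession from the Schr\"odinger equation.

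We first describe the model. The Hilbert space is $L^2(\R^3)\otimes\C^2\otimes\mathcal F$, where $\mathcal F$ is the symmetric Fock space over $L^2(\R^3\times\{1,2\})$, with vacuum $\Omega$. We set $\hbar$, $c$ and the bare mass equal to one. Integrals over $k$ include the sum over the polarization index $j$. Let
\[
\hf=\int|k|\,a^*(k)a(k)\,dk,\qquad \pf=\int k\,a^*(k)a(k)\,dk,\qquad \Phi(f)=a^*(f)+a(f).
\]
With real polarization vectors $e_j(k)$ the quantized fields are
\[
A_\varphi(x)=\Phi(e^{-ik\cdot x}\rho),\qquad B_\varphi=\nabla\wedge A_\varphi,\qquad
\rho(k,j)=\frac{\vp(k)}{\sqrt{2|k|}}\,e_j(k).
\]
The form factor $\vp$ is real, radial and bounded, with $\int|k|\,\vp(k)^2dk<\infty$ and $\vp(k)=(2\pi)^{-3/2}+O(|k|)$. A sharp ultraviolet cutoff is allowed.

The external potentials $\ax,\px$ belong to $C^\infty_{\rm b}$, that is, they are bounded together with all derivatives. We absorb a factor $e$ in them and put $\bx=\nabla\wedge\ax$. The Hamiltonian is
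\[
\tfrac12\big\{\sigma\cdot\big(-i\nabla_x-\ax(\e x)-eA_\varphi(x)\big)\big\}^2+\px(\e x)+\hf .
\]
We conjugate it with $e^{ix\cdot\pf}$, which changes neither $x$ nor $\sigma$, and use the macroscopic variables $q=\e x$, $\tau=\e t$. Then $\hat p=-i\e\nabla_q$ is the total momentum and the Hamiltonian reads
\begin{equation}\label{He}
H^\e=H\big(\hat p-\ax(q)\big)+\px(q)-\tfrac\e2\,\sigma\cdot\bx(q),
\end{equation}
where
\[
H(p)=\tfrac12\Pi(p)^2-\tfrac e2\,\sigma\cdot B_\varphi(0)+\hf,\qquad \Pi(p)=p-\pf-eA_\varphi(0).
\]
The interaction is bounded relative to the operator at $e=0$, with bound $C|e|$; see \cite[Section 1]{HS}. For small $e$ these Hamiltonians are therefore self-adjoint on the uncoupled domains. The dispersion relation and the velocity of the dressed electron are
\[
E(p)=\inf\spec H(p),\qquad v(p)=\nabla E(p).
\]
Deleting all photon modes with $|k|<\ka$ defines $\mathcal H_\ka=\C^2\otimes\mathcal F(|k|\ge\ka)$ and, on it, $H_\ka(p)$, $\Pi_\ka(p)$ and $E_\ka(p)=\inf\spec H_\ka(p)$.

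Fix $\pmx<1$. In Proposition \ref{spec} we show, for small $e$ and $|p|\le\pmx$, that $E$ is smooth with $|v|<1$. We also construct isometries $J_\ka(p)$ from $\C^2$ onto the ground state subspace of $H_\ka(p)$. For $|p|>\pmx$ we put $J_\ka(p)=0$.

The Lorentz equations are
\begin{equation}\label{lor}
\dot q=v(p),\qquad \dot p=F(q,p)=-\nabla\px(q)+v(p)\wedge\bx(q).
\end{equation}
We fix a solution $z_\tau=(q_\tau,p_\tau)$, $0\le\tau\le\tau_*$, with $|p_\tau|<\pmx$, and choose the gauge so that $\ax(q_0)=0$. The Gaussian centered at $z_0$ and its Wigner function are
\[
u^\e(q)=(\pi\e)^{-3/4}e^{-|q-q_0|^2/2\e+ip_0\cdot q/\e},\qquad w^\e(z)=(\pi\e)^{-3}e^{-|z-z_0|^2/\e}.
\]
For a unit spinor $\chi$ we consider the dressed wave packet
\begin{equation}\label{init}
\psi^\chi_0=J_{\e^2}(\hat p)\,u^\e\chi,\qquad \psi^\chi_\tau=e^{-i\tau H^\e/\e}\psi_0^\chi .
\end{equation}
Here the modes $|k|<\e^2$ start in the vacuum, so that $\psi_0^\chi$ lies in Fock space. The time evolution has no infrared cutoff. The norm of $\psi_0^\chi$ is one up to an exponentially small error.

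With $\gamma=(1-v^2)^{-1/2}$, the Lorentz--Dirac force is
\begin{equation}\label{LD}
\fld=\frac{e^2}{6\pi}\Big\{\frac d{d\tau}\big(\gamma^2\dot v+\gamma^4(v\cdot\dot v)v\big)-\big(\gamma^4\dot v^2+\gamma^6(v\cdot\dot v)^2\big)v\Big\}.
\end{equation}
Following Landau and Lifshitz \cite[\S76]{LL}, we compute the time derivatives from \eqref{lor}. Then $\fld$ is a smooth function of $(q,p)$. Let $q^\e_\tau(z)$ be the position for the solution of
\begin{equation}\label{LL}
\dot q=v(p),\qquad \dot p=F(q,p)+\e\fld(q,p)
\end{equation}
which starts at $z$. For small $\e$ it exists up to time $\tau_*$ if $z$ lies in a small fixed ball $\mathcal U$ around $z_0$. Our main result is the following.

\begin{theorem}\label{main1}
There is $e_0>0$, depending only on $\pmx$ and $\vp$, such that the following holds for $|e|\le e_0$. Suppose that $\ax$ and $\nabla\px$ vanish near $q_0$, and let $f\in C^\infty_{\rm b}(\R^3)$. Then, for small $\e$ and $0\le\tau\le\tau_*$,
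\begin{equation}\label{thm1}
\Big|\,\frac12\sum_{\chi=\uparrow,\downarrow}\big(\psi^\chi_\tau,f(q)\psi^\chi_\tau\big)-\int_{\mathcal U}f\big(q^\e_\tau(z)\big)\,w^\e(z)\,dz\,\Big|\le C\e^{16/15}.
\end{equation}
\end{theorem}

Let us comment on the statement. The force $\fld$ changes the classical average at order $\e$, so \eqref{thm1} identifies it together with its coefficient. There is no expansion in $e$ or in the velocity, and no dipole approximation. The ultraviolet cutoff enters \eqref{LL} only through $E$. The self-force is that of a relativistic point charge, although $H^\e$ is not Lorentz invariant.

The packet has width $\e^{1/2}$, and its spreading also contributes at order $\e$. This is why we compare with an ensemble. A field-free start avoids an initial jump of the acceleration. For a polarized electron there are two further terms of order $\e$, which are given in \eqref{pol}. We do not estimate $e_0$ numerically. Nor do we reach $\tau\sim\e^{-1}$, the time on which a trapped electron would radiate a finite fraction of its energy.

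For the classical Abraham model the radiation reaction was derived by Kunze and Spohn \cite{KS}. That model is the limit $\hbar\to0$ of the Pauli--Fierz model at fixed charge distribution, see \cite{JL}. This regime differs from ours, in which the photon cloud remains fully quantum. Higuchi and Martin \cite{HM} found the Lorentz--Dirac position shift in formal perturbation theory to order $e^2$, and we follow them in detecting the force through the mean position.

Rigorous adiabatic theory for dressed particles with a gap goes back to \cite{TS}; see also \cite{Te}. For massless photons, Bach, Chen, Faupin, Fr\"ohlich and Sigal \cite{BCFFS} treat a spinless electron in a scalar potential. Their error is small for $t\ll\e^{-2/3}$, whereas radiation reaction has to be resolved over $t\sim\e^{-1}$. Tenuta and Teufel \cite{TT,Ten} treat heavy particles with vanishing velocities. They obtain Larmor's formula for the radiated energy, but no damping term in the motion. We know of no earlier rigorous derivation of \eqref{LD} from the full Pauli--Fierz Hamiltonian.

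The proof splits the field at $\ka=\e^{13/14}$, slightly above the frequencies of the emitted radiation. The hard photons have a gap of order $\ka\gg\e$. In Section 2 we show that a derivative in $p$ of their spectral data costs less than any power of $\ka^{-1}$. In Section 3 we can therefore eliminate the hard photons to arbitrary order in $\e/\ka$. The soft photons are not adiabatic and are kept as dynamical variables. They carry so little energy that their effect on the electron can be linearized. In Section 4 we show that they follow Maxwell's equations with the classical source, and we compute their momentum. Its part of order $\ka$ turns $E_\ka$ into $E$, and its part of order $\e$ gives \eqref{LD}. An $\e$-dependent infrared scale is also used in \cite{BCFFS,TT,Ten}.

We turn to the spin. Let $P_\ka=J_\ka J_\ka^*$, $W_\ka=H_\ka-E_\ka$ and $R_\ka=W_\ka^{-1}(1-P_\ka)$. We define three vectors of $2\times2$ matrices by
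\begin{equation}\label{SCM}
\mathsf S=\lim_{\ka\to0}J_\ka^*\sigma J_\ka,\qquad
\mathsf C=\lim_{\ka\to0}iJ_\ka^*\nabla J_\ka,\qquad
\mathsf M=\lim_{\ka\to0}\tfrac12J_\ka^*\big(\sigma+i\,\Pi_\ka\wedge R_\ka\Pi_\ka\big)J_\ka .
\end{equation}
They are the spin, the Berry connection and the magnetic moment of the dressed electron. Let $\chi_\tau$ solve
\begin{equation}\label{BMT}
i\dot\chi_\tau=h_1(z_\tau)\chi_\tau,\quad\chi_0=\chi,\qquad
h_1(q,p)=-F(q,p)\cdot\mathsf C(p)-\bx(q)\cdot\mathsf M(p).
\end{equation}

\begin{theorem}\label{main2}
Let $|e|\le e_0$. The limits \eqref{SCM} exist in $C^\infty(|p|\le\pmx)$. Without any assumption on the fields at $q_0$, for small $\e$ and $0\le\tau\le\tau_*$,
\[
\big|(\psi^\chi_\tau,\sigma\psi^\chi_\tau)-(\chi_\tau,\mathsf S(p_\tau)\chi_\tau)\big|\le C\e^{1/15}.
\]
Moreover there are finite positive numbers $m_{\rm eff}$, $Z$, $g$ such that
\[
\nabla^2E(0)=\frac1{m_{\rm eff}},\qquad \mathsf S(0)=Z\sigma,\qquad \mathsf M(0)=\frac g{4m_{\rm eff}}\,\sigma .
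\]
\end{theorem}

Consider a region with uniform $\bx$ and constant $\px$. As the velocity tends to zero, the orbital frequency tends to $|\bx|/m_{\rm eff}$ and the spin frequency to $g/2$ times this value. Thus the nonperturbative $g$-factor of \cite{PST} converges when the infrared cutoff is removed, and its limit is the dynamical $g$-factor of the massless model.

\section{Spectral properties}

Put $\theta=(1-\pmx)/10$. In this section $C$ denotes constants depending only on $\theta$ and $\vp$. We write $m=O_*(\ka^s)$ if $m$ and each of its $p$-derivatives are $O(\ka^{s-\delta})$ for every $\delta>0$, uniformly in $|p|\le\pmx$ and $|e|\le e_0$.

Let $D_\ka\subset\mathcal H_\ka$ be the domain of $\pf^2+\hf$. For bounded $p$ its graph norm is equivalent to that of $H_\ka(p)$, uniformly in $\ka$. For complex $p$, $H_\ka(p)$ is an entire family of m-sectorial operators on $D_\ka$. For $|\im p|\le1$,
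\begin{equation}\label{form}
\re H_\ka(p)=H_\ka(\re p)-\tfrac12|\im p|^2,\qquad
\|\Pi_\ka(p)y\|^2\le2\re(y,H_\ka(p)y)+C\|y\|^2 .
\end{equation}
Let $\vartheta$ be $\sigma_2$ times complex conjugation of the wave functions in $k$-space. It is antiunitary with $\vartheta^2=-1$. It anticommutes with $\sigma$ and $B_\varphi(0)$, and commutes with $\Pi_\ka(p)$ and $H_\ka(p)$ for real $p$. Hence eigenvalues of finite multiplicity have even multiplicity. This is Kramers' theorem, as applied in \cite{LMS}.

For $|v|<1$ define
\begin{equation}\label{cloud}
\alpha_v(k)=\frac{e\,v\cdot\rho(k)}{|k|-v\cdot k},\qquad
\Sigma_{\ka'}^\ka(v)=-\int_{\ka'\le|k|<\ka}(|k|-v\cdot k)\,\alpha_v^2\,dk .
\end{equation}
Let $\Omega^\ka_{\ka'}(v)$ be the coherent vector with amplitude $\alpha_v$ on $\ka'\le|k|<\ka$. For $|v|\le1-8\theta$, the function $\Sigma^\ka_{\ka'}$ and its derivatives are $O(\ka)$. The derivatives of $\Omega^\ka_{\ka'}$ are bounded by powers of $1+\log(\ka/\ka')$. Since this vector is real and normalized,
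\begin{equation}\label{real}
(\Omega^\ka_{\ka'},\nabla_v\Omega^\ka_{\ka'})=0.
\end{equation}

\begin{proposition}\label{spec}
There is $e_0>0$ such that the following holds for $|e|\le e_0$, $|p|\le\pmx$ and small $\ka$.
\begin{enumerate}
\item[(i)] $E$ is smooth, $|v|\le1-8\theta$, and $E=E_\ka+\Sigma_0^\ka(v)+O_*(\ka^2)$.
\item[(ii)] $E_\ka(p)$ is an isolated eigenvalue of multiplicity two. There is an isometry $J_\ka(p)$ from $\C^2$ onto its eigenspace with $\vartheta J_\ka=J_\ka\vartheta$. As operators into $D_\ka$, $J_\ka=O_*(1)$ and $R_\ka=O_*(\ka^{-1})$.
\item[(iii)] $\|J_{\ka'}-J_\ka\otimes\Omega^\ka_{\ka'}(v)\|\le C_\delta\ka^{1-\delta}$ for $0<\ka'<\ka$ and every $\delta>0$.
\item[(iv)] The limits \eqref{SCM} are attained with error $O_*(\ka)$. They are smooth, Hermitian and traceless.
\end{enumerate}
\end{proposition}

We add the photons shell by shell and use a Bloch--Nordsieck transformation, as in the work of Pizzo \cite{Pi}. For regularity of the mass shell see \cite{Ch,CFP,FP}, and \cite{AH} for the Nelson model. We need all derivatives of the reduced resolvent as well, and obtain them by running the induction at complex momenta.

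\subsection{Adding one shell}

Fix a real $p_*$ with $|p_*|\le\pmx$, and let $\cB(r)=\{p\in\C^3:|p-p_*|<r\}$. We call $(\ka,r,M,\beta)$, with $M\ge1$, \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A.1)] $E_\ka$ extends holomorphically to $\cB(r)$. For real $p\in\cB(r)$ it is an eigenvalue of multiplicity two.
\item[(A.2)] $\|(W_\ka(p)+w)^{-1}\|\le M/|w|$ for $p\in\cB(r)$, $\re w\ge-\theta\ka$, $w\ne0$.
\item[(A.3)] $|\nabla E_\ka|\le\beta$ and $\|\nabla^2E_\ka\|\le1+\beta$ on $\cB(r)$, and $E_\ka(p)\ge E_\ka(p_*)-\beta|p-p_*|$ for all $p\in\R^3$.
\end{enumerate}
In this case contour integration over $|w|=\theta\ka$ extends $P_\ka$ and $R_\ka$ holomorphically to $\cB(r)$, with
\begin{equation}\label{PR}
\|P_\ka\|\le M,\qquad\|R_\ka\|\le M/(\theta\ka).
\end{equation}

\begin{lemma}\label{step}
There is $K\ge2$, depending only on $\theta$ and $\vp$, with the following property. Let $(\ka,r,M,\beta)$ be admissible, $\beta\le1-8\theta$, $\ell\ge K$, and
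\begin{equation}\label{small}
(M\ell)^7\big(r+\ka^{1/2}/r\big)\le1 .
\end{equation}
Then $(\ka',r/K,KM,\beta+K\ka^{1/2}/r)$ is admissible for $\ka/\ell\le\ka'\le\ka/2$. Let $v_*=\nabla E_\ka(p_*)$ and let $\psi$ be a normalized ground state of $H_\ka(p_*)$. Then, at $p=p_*$,
\begin{equation}\label{fine}
|E_{\ka'}-E_\ka-\Sigma^\ka_{\ka'}(v_*)|\le KM\ka^2/r,\qquad
\|(1-P_{\ka'})\,\psi\otimes\Omega^\ka_{\ka'}(v_*)\|\le KM\ell\ka/r .
\end{equation}
\end{lemma}

\begin{proof}
Put $L=M\ell$ and $\eta=r+\ka^{1/2}/r$. The constants $C$ below do not depend on $K$, which is chosen large at the end. The index s refers to the modes $\ka'\le|k|<\ka$, and $S=\hs+\ka$. If $f$ is supported in these modes and $|f|\le C|k|^{n-1/2}$ with $n\ge0$, then
\begin{equation}\label{field}
\|S^ma^\sharp(f)S^{-m-1/2}\|\le C_m\ka^{n+1/2},\qquad m\ge0 .
\end{equation}
This follows from $\|a^\sharp(f)y\|\le\||k|^{-1/2}f\|\|\hs^{1/2}y\|+\|f\|\|y\|$ by commuting with $S$ and interpolating. It remains true for $\ka'=0$, and for $S=\hs+\mu$ with $\mu\ge\ka$.

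Apply the Weyl transformation $a\mapsto a+\alpha_{v_*}$ in the shell. It leaves $\bs$ unchanged, since $\alpha_{v_*}$ is real. It maps $\ps+eA_{\rm s}$ to $\ps+\cA$ and $\hs$ to $\hs+v_*\cdot\cA+\Sigma^\ka_{\ka'}(v_*)$. Here, with all functions restricted to the shell,
\[
\cA=\Phi(k\alpha_{v_*}+e\rho)+\int(k\alpha_{v_*}^2+2e\rho\,\alpha_{v_*})\,dk,
\]
which obeys \eqref{field} with $n=0$. Thus $H_{\ka'}(p)-E_\ka(p)-\Sigma^\ka_{\ka'}(v_*)$ is unitarily equivalent to $T+V$, where $V=V_1+V_2$ and
\begin{align*}
T&=H_\ka(p-\ps)+\hs-E_\ka(p),\\
V_1&=-\cA\cdot U,\qquad U=\nabla_pT=\Pi_\ka(p-\ps)-\nabla E_\ka(p),\\
V_2&=(v_*-\nabla E_\ka(p))\cdot\cA+\tfrac12\cA^2+\tfrac12\textstyle\sum_i[P_{{\rm s},i},\cA_i]-\tfrac e2\sigma\cdot\bs .
\end{align*}

\emph{Step 1: the resolvent of $T$.} Let $r_1=\theta r/2$, $p\in\cB(r_1)$, and
\[
w\in\mathcal W=\{\re w\ge-2\theta\ka',\ |w|\ge\theta\ka'/4\}.
\]
We claim that $G=(T+w)^{-1}$ satisfies
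\begin{equation}\label{G}
\|(|w|+\hs)G\|\le CM,\qquad\text{hence}\quad\|SG\|\le CL .
\end{equation}
Decompose $T$ over the joint spectrum of $(\ps,\hs)$. Its points $(k,\omega)$ satisfy $|k|\le\omega$, and either $\omega=0$ or $\omega\ge\ka'$. For $\omega=0$ the claim is (A.2).

For $\ka'\le\omega\le r/2$ the fiber of $T$ is $W_\ka(p-k)+t$, with $t=\omega+E_\ka(p-k)-E_\ka(p)$. Here $|t-\omega|\le\beta\omega$. So $\re(t+w)\ge6\theta\omega$ and $|w|+\omega\le C|t+w|$, and (A.2) applies at $p-k$.

For $\omega>r/2$ let $t$ be in the numerical range of the fiber. By \eqref{form} and (A.3),
\[
\re t\ge8\theta\omega-3r_1\ge5\theta\omega,\qquad|\im t|\le Cr_1(1+\re t)\le C\re t .
\]
Again $|w|+\omega\le C|t+w|$, so the fiber resolvent is bounded by $C/(|w|+\omega)$. This proves \eqref{G}. For $\omega\ne0$ the lower bound on $|w|$ was not used.

\emph{Step 2: the perturbation.} In each fiber \eqref{form} gives
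\begin{equation}\label{U}
\|Uy\|^2\le C\|y\|^2+C\|y\|\,\|(T+w)y\| .
\end{equation}
Each term of $[T,\cA]$ is a field operator with an extra factor $k$, possibly multiplied on the right by $U$. From \eqref{field}, \eqref{U} and (A.3) we obtain
\begin{equation}\label{V}
\|V_1y\|+\ka^{-1}\|[T,\cA]y\|\le C\big(\|Sy\|+\ka\|(T+w)y\|\big),\qquad\|V_2y\|\le Cr\|Sy\| .
\end{equation}
So $\|VG\|\le CL$. This is not small, but we now show that $(VG)^2$ is.

Since $GUG=-\nabla_pG$, Cauchy's estimate and \eqref{G} give $\|S\,GUG\|\le CL/r$ on $\cB(r_1/2)$. In the fibers with $\omega\ge1$ we have $\|G\|\le C/\omega$, and $\|UG\|\le C\omega^{-1/2}$ by \eqref{U}. Hence also $\|S^{3/2}GUG\|\le CL/r$. Now use the identity
\[
GV_1G=-\cA\cdot GUG+G[T,\cA]\cdot GUG,
\]
together with \eqref{field}, \eqref{V} and $\ka\|UG\|\le CL$. The result is $\|SGV_1G\|\le CL^2\ka^{1/2}/r$. Adding $V_2$ and using \eqref{V} once more, we find
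\[
\|SGVG\|\le CL^2\eta,\qquad\|(VG)^2\|\le CL^2\eta .
\]
By \eqref{small}, for large $K$ the inverse $(1+VG)^{-1}=(1-VG)(1-(VG)^2)^{-1}$ exists and has norm at most $CL$. Therefore
\[
\widetilde G=(T+V+w)^{-1}=G-GVG(1+VG)^{-1},\qquad\|\widetilde G-G\|\le CL^3\eta/\ka .
\]
For $|w|\le L^3\ka$ this gives $|w|\,\|\widetilde G-G\|\le1/2$. For $|w|\ge L^3\ka$, the bounds \eqref{field}--\eqref{V} give $\|V_1G\|^2\le CM^2\ka/|w|+CM\ka$ and $\|V_2G\|\le CMr$, so that $\|VG\|\le1/2$. Thus $\|\widetilde G\|\le CM/|w|$ on all of $\mathcal W$.

\emph{Step 3: admissibility.} Integrate $\widetilde G$ and $G$ over $|w|=\theta\ka'/4$. The resulting Riesz projections, $\widetilde P$ and $P_\ka\otimes|\Omega\rangle\langle\Omega|$, differ by at most $1/2$ in norm. So $\widetilde P$ has rank two. The function $\lambda(p)=\frac12{\rm Tr}\,(T+V)\widetilde P$ is holomorphic on $\cB(r_1/2)$, and $|\lambda|\le\theta\ka'/4$.

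For real $p$ there is no spectrum to the left of the contour, and by Kramers' theorem the two eigenvalues inside it coincide. Hence $(T+V-\lambda)\widetilde P=0$ for real $p$, and by analyticity for complex $p$. This gives (A.1), with
\[
E_{\ka'}=E_\ka+\Sigma^\ka_{\ka'}(v_*)+\lambda .
\]
The function $(w+\lambda)\widetilde G$ is bounded by $CM$ on $\mathcal W$ and extends holomorphically to the inside of the contour. The maximum principle gives (A.2).

On $\cB(r_1/4)$ we have $|\nabla\lambda|\le C\ka/r$ and $\|\nabla^2\lambda\|\le C\ka/r^2$. This proves (A.3) in that ball. For all real $p$, \eqref{form}, \eqref{field} and (A.3) at scale $\ka$ give
\begin{equation}\label{lower}
\begin{split}
H_{\ka'}(p)&\ge(1-C\ka^{1/2})\big(H_\ka(p-\ps)+\hs\big)-C\ka^{1/2}\\
&\ge E_\ka(p_*)-\beta|p-p_*|-C\ka^{1/2}.
\end{split}
\end{equation}
Since $E_{\ka'}(p_*)\le E_\ka(p_*)+C\ka$, the last part of (A.3) follows for $|p-p_*|\ge r_1/4$ as well.

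\emph{Step 4: proof of \eqref{fine}.} Take $p=p_*$, so that the first term of $V_2$ vanishes. Put $y_0=\psi\otimes\Omega$, $y_i=(\partial_iP_\ka)\psi\otimes\Omega$, and $y=y_0-\sum_i\cA_iy_i$. Differentiating $W_\ka P_\ka=0$ gives $Ty_i=-U_iy_0$. By \eqref{PR} and \eqref{form}, $\|y_i\|+\|Uy_i\|\le CM/r$. Moreover
\[
(T+V)y=V_2y-\sum_i\big([T,\cA_i]+V_1\cA_i\big)y_i .
\]
These vectors contain at most three shell photons, and on such vectors $S\le4\ka$. By \eqref{field}, $\|(T+V)y\|\le CM\ka^2/r$ and $\|y-y_0\|\le CM\ka/r$. The operator $T+V$ is self-adjoint with spectrum in $\{\lambda\}\cup[2\theta\ka',\infty)$. The spectral theorem gives \eqref{fine}.
\end{proof}

\subsection{Proof of Proposition \ref{spec}}

For $n\ge n_0$ set
\[
M_n=\ell_n=K^n,\qquad r_n=K^{-15n},\qquad\ka_n=K^{-n^2/4}.
\]
For large $n_0$ condition \eqref{small} holds for all $n\ge n_0$, and $\sum_{n\geq n_0}K\ka_n^{1/2}/r_n\le\theta$.

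To start the induction, write $H_{\ka_{n_0}}(p)-p^2/2=T+V$, where $T=\hf-p\cdot\pf+\frac12\pf^2$ and $V$ is the interaction. For $p\in\cB(\theta/2)$ the multiplication operator $T$ satisfies $\re T\ge9\theta\hf+\frac12\pf^2$ and $|\im T|\le\hf$. On $\mathcal W$, taken with $\ka'=\ka_{n_0}$, we thus have $\|G\|\le C/|w|$ and $\|VG\|\le C(n_0)|e|$. Step 3 applies for small $e$, and $\lambda=O(e)$. In place of \eqref{lower} we use the relative bound $C|e|$ and
\[
\tfrac12(p-\pf)^2+\hf\ge\tfrac12p_*^2-\pmx|p-p_*|,\qquad p\in\R^3.
\]
Hence $(\ka_{n_0},r_{n_0},M_{n_0},1-9\theta)$ is admissible for $|e|\le e_0$, uniformly in $p_*$.

By Lemma \ref{step} all scales $\ka_n$ are admissible, with $\beta\le1-8\theta$. Every $\ka\in(\ka_{n+1}/2,\ka_n/2]$ is reached in one step from $\ka_n$. For such $\ka$, any fixed power of $K^n$ is $O(\ka^{-\delta})$ for every $\delta>0$. So \eqref{PR} and Cauchy's estimates give $E_\ka,P_\ka=O_*(1)$ and $R_\ka=O_*(\ka^{-1})$. The bounds in $D_\ka$ follow from $W_\ka P_\ka=0$ and $W_\ka R_\ka=1-P_\ka$.

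We use the interpolation inequality for $C^m$ norms on a ball in the following form. If a function is $O_*(1)$ and its supremum is $O(\ka^{s-\delta})$ for all $\delta>0$, then it is $O_*(\ka^s)$. For one step $\ka\to\ka'$, \eqref{fine} thus gives
\[
E_{\ka'}=E_\ka+\Sigma^\ka_{\ka'}(\nabla E_\ka)+O_*(\ka^2).
\]
Summing over the steps, $E_\ka$ converges in $C^\infty$ with error $O_*(\ka)$. The limit is $E$. Indeed, \eqref{lower} holds also for $\ka'=0$ and gives $E\ge E_\ka-C\ka^{1/2}$, while the trial vector $\psi\otimes\Omega$ gives $E\le E_\ka+C\ka^2$. We may now replace $\nabla E_\ka$ by $v$ in each step. Summing again yields (i).

Define $J_{\ka_{n_0}}\chi$ by normalizing $P_{\ka_{n_0}}(\chi\otimes\Omega)$. In each step define $J_{\ka'}\chi$ by normalizing $P_{\ka'}(J_\ka\chi\otimes\Omega^\ka_{\ka'}(\nabla E_\ka))$. All these maps intertwine $\vartheta$, and a Hermitian $2\times2$ matrix commuting with $\vartheta$ is a scalar. So one positive factor, independent of $\chi$, makes each of them an isometry; compare the lower bound in \cite{HS}. By \eqref{fine} and interpolation, in each step
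\begin{equation}\label{J}
J_{\ka'}=\widehat J+O_*(\ka),\qquad\widehat J=J_\ka\otimes\Omega^\ka_{\ka'}(v).
\end{equation}
Here derivatives of $J_\ka$ cause no loss. The product over the first $n$ steps involves $O(n)$ factors with bounded product of norms, and each derivative of a factor costs at most a fixed power of $K^n$. This proves (ii), and summing \eqref{J} proves (iii).

By \eqref{J} and \eqref{real}, $J^*\sigma J$ and $J^*\nabla J$ change by $O_*(\ka)$ in one step. Differentiating $W_\ka J_\ka=0$ gives
\begin{equation}\label{mom}
J_\ka^*\Pi_{\ka,i}R_\ka\Pi_{\ka,j}J_\ka=-J_\ka^*(\partial_iW_\ka)\,\partial_jJ_\ka .
\end{equation}
On the right side at scale $\ka'$ we replace the two factors $J_{\ka'}$ by $\widehat J$, one at a time, letting $\partial_iW_{\ka'}$ act on the other factor. Next,
\[
\nabla W_{\ka'}=\nabla W_\ka-\ps-eA_{\rm s}+O_*(\ka),\qquad(\ps+eA_{\rm s})\,\Omega^\ka_{\ka'}(v)=O_*(\ka).
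\]
With \eqref{real} we see that \eqref{mom} also changes by $O_*(\ka)$. Summing gives the convergence in (iv). The matrices in \eqref{SCM} are Hermitian and anticommute with $\vartheta$, so they are traceless.\qed

\section{Adiabatic decoupling}

From now on
\[
\nu=\tfrac1{14},\qquad\ka=\e^{1-\nu},\qquad\mu=\ka^3/\e^2=\e^{1-3\nu}.
\]
The index s now refers to all modes $|k|<\ka$. We put
\[
\xi=\ps+eA_{\rm s},\qquad S=\hs+\mu .
\]
For functions of $(q,p)$, the notation $O_*$ includes derivatives in both variables. For numbers, vectors and operators it refers to the norm. All bounds are uniform in $0\le\tau\le\tau_*$. We drop the index $\ka$ from $J$, $W$ and $R$, and the index $\chi$ from $\psi_\tau$.

\subsection{The effective Hamiltonian}

For an operator-valued symbol $m$, let $\Op(m)$ be the $\e$-Weyl quantization of $m(q,p-\ax(q))$. In terms of the kinetic momentum $p$, the Poisson bracket is
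\[
\{m,m'\}=\nabla_pm\cdot\nabla_qm'-\nabla_qm\cdot\nabla_pm'-\bx\cdot(\nabla_pm\wedge\nabla_pm').
\]
The function $h_0=E+\px$ generates the flow \eqref{lor}.

We use the Calder\'on--Vaillancourt theorem and the composition formula \cite[Appendix A]{Te}. They state that
\begin{equation}\label{weyl}
\Op(m)=O(1),\qquad\Op(m)\Op(m')=\Op\big(mm'+\tfrac\e{2i}\{m,m'\}\big)+O(\e^2).
\end{equation}
If one symbol is scalar, then also $\frac i\e[\Op(m),\Op(m')]=\Op\{m,m'\}+O(\e^2)$. The constants involve only the suprema of finitely many derivatives of the symbols, and do not depend on the Hilbert spaces. The composition formula also holds if $m$ is polynomial in $p$ and $m'$ has bounded support in $p$.

In this notation \eqref{He} reads
\begin{equation}\label{split}
H^\e=\Op\big(H_\ka+\px-\tfrac\e2\sigma\cdot\bx\big)-\xi\cdot\Op(\Pi_\ka)+\hs+\tfrac12\xi^2-\tfrac e2\sigma\cdot\bs .
\end{equation}
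The next lemma is a variant of the space-adiabatic construction \cite{PST,Te}. Only the first order of \eqref{weyl} is kept, but the resulting equation is solved to high order in $\e/\ka$. For $X(q,p):\C^2\to D_\ka$ let
\[
\cL X=-i\{h_0,X\}-\tfrac i2\{W,X\}-\tfrac12\sigma\cdot\bx X .
\]

\begin{lemma}\label{symbol}
On $\R^3\times\{|p|\le\pmx\}$ there are an isometry $X=J+O_*(\e^\nu)$, with the error measured in $D_\ka$, and a Hermitian matrix $h=h_1+O_*(\e^\nu)$, such that
\begin{equation}\label{X}
WX+\e\cL X=\e Xh+O_*(\e^2).
\end{equation}
One has $X=J$ over any open set on which $\nabla\px$ and $\bx$ vanish.
\end{lemma}

\begin{proof}
For $Q=(1-P_\ka)Q=O_*(\e^\nu)$ with values in $D_\ka$, define
\[
X=J(1-Q^*Q)^{1/2}+Q,\qquad h=(1-Q^*Q)^{-1/2}J^*\cL X,\qquad\mathcal TQ=\e R(Xh-\cL X).
\]
Then $X^*X=1$ and $J^*(Xh-\cL X)=0$. It follows that
\[
WX+\e\cL X-\e Xh=W(Q-\mathcal TQ).
\]
By Proposition \ref{spec}, $\e R=O_*(\e^\nu)$. Hence $\mathcal TQ=O_*(\e^\nu)$, and $Q-Q'=O_*(\e^s)$ implies $\mathcal TQ-\mathcal TQ'=O_*(\e^{s+\nu})$. The choice $Q=\mathcal T^{27}0$ gives \eqref{X}. By \eqref{mom} and Proposition \ref{spec}(iv), $J^*\cL J=h_1+O_*(\ka)$, so $h=h_1+O_*(\e^\nu)$. In a field-free open set $\cL J=0$, and all iterates vanish there.

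It remains to make $h$ Hermitian. By \eqref{X},
\[
h=\e^{-1}X^*WX+X^*\cL X+O_*(\e).
\]
The term $iX^*\{h_0,X\}$ is Hermitian because $X^*X=1$. Write $\{W,X\}=\sum c_{ab}\,\partial_aW\partial_bX$ with $c$ real and antisymmetric. Differentiating $WX=O_*(\e)$ shows that
\[
iX^*\{W,X\}=-i\sum c_{ab}\,(\partial_aX)^*W\partial_bX+O_*(\e),
\]
and the first term on the right is Hermitian. Thus $h-h^*=O_*(\e)$, and we may replace $h$ by its Hermitian part.
\end{proof}

Choose $p_1<\pmx$ with $|p_\tau|<p_1$ for all $\tau$. Let $\zeta,\tilde\zeta\in C_0^\infty(|p|<\pmx)$ take values in $[0,1]$, with $\zeta=1$ for $|p|\le p_1$ and $\tilde\zeta=1$ near the support of $\zeta$. Without changing notation, we multiply $X$ by $\zeta$ and $E$, $E_\ka$, $h$ by $\tilde\zeta$. We keep $v=\nabla E$ and $h_0=E+\px$. All symbols are now defined on $\R^6$. The bound $WX=O_*(\e)$ persists. Equation \eqref{X} acquires an extra term $\e m_0$, where $m_0=O_*(1)$ vanishes for $|p|\le p_1$.

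On $L^2(\R^3)\otimes\C^2\otimes\mathcal F(|k|<\ka)$ we define
\[
\he=\Op(E_\ka+\px+\e h)-\xi\cdot\Op(v)+\hs,\qquad I=\Op(X)-\xi\cdot\Op(\nabla_pX).
\]
By \eqref{field}, $\he$ is $S$-bounded and $[\he,S]$ is $S^{1/2}$-bounded. By Nelson's commutator theorem \cite[Theorem X.37]{RS}, $\he$ is therefore essentially self-adjoint on $D(S)$. The operator $I$ maps $D(S^3)$ into $D(H^\e)$.

\begin{lemma}\label{inter}
For $\Psi\in D(S^3)$,
\[
\big\|\big(H^\e I-I\he-\e\Op(m_0)\big)\Psi\big\|\le O_*(1)\big(\|S^2\Psi\|+\|S^3\Psi\|\big).
\]
\end{lemma}

\begin{proof}
Insert \eqref{split}. The soft operators commute with every $\Op(\cdot)$ that occurs. By \eqref{weyl} and \eqref{X}, the terms of $H^\e I-I\he$ without soft operators add up to
\[
\Op(WX+\e\cL X-\e Xh)+O_*(\e\ka)=\e\Op(m_0)+O_*(\e\ka).
\]
The coefficient of $-\xi$ is
\[
\Op\big((\Pi_\ka-v)X+W\nabla_pX\big)+O_*(\e)=\Op\big(\nabla_p(WX)\big)+O_*(\ka)=O_*(\ka).
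\]
Every other term is an operator $O_*(1)$ times one of $[\hs,\xi_i]$, $\bs$, $\xi_i\xi_j$, $\bs\xi_i$ or $\xi^2\xi_i$. By \eqref{field} the first three are bounded by $CS^2$ and the last two by $CS^3$, while $\xi$ is bounded by $CS$. Since $\e\le\ka\le S$, the lemma follows.
\end{proof}

\subsection{Propagation of the wave packet}

Let
\[
\Psi_0=\zeta(\hat p)\,\Omega^\ka_{\e^2}(v(\hat p))\,u^\e\chi,\qquad\Psi_\tau=e^{-i\tau\he/\e}\Psi_0 .
\]
We write $\Psi_0=\Op(\Gamma)u^\e\chi$, where $\Gamma=O_*(1)$ is a symbol with values in the soft Fock space. The norm of $\Psi_0$ is one up to an exponentially small error, which we ignore. We abbreviate $\langle\,\cdot\,\rangle_\tau=(\Psi_\tau,\,\cdot\,\Psi_\tau)$.

\begin{lemma}\label{packet}
\begin{enumerate}
\item[(i)] $\|S^n\Psi_\tau\|\le C_n\mu^n$ for all $n\in\mathbb N$.
\item[(ii)] Let $m=O_*(1)$ take values in the operators from $\C^2$ to a Hilbert space. Then $(\Op(m)-m(z_\tau))\Psi_\tau=O_*(\e^{1/2})$. If $m$ vanishes in a ball of fixed radius around $z_\tau$, the bound improves to $O_*(\mu)$.
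\item[(iii)] $\langle N\rangle_\tau=(\chi_\tau,N\chi_\tau)+O_*(\e^\nu)\|N\|$ for every $2\times2$ matrix $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In a coherent state the cumulants of $\hs$ are $\int|k|^n\alpha_v^2\,dk\le C\ka^n$. This gives the bound at $\tau=0$. The only part of $\he$ which does not commute with $S$ is $-eA_{\rm s}\cdot\Op(v)$. By \eqref{field}, $S^n\he S^{-n}=\he+B_n$ with
\[
\|B_n\|\le C_n\ka^{3/2}\mu^{-1/2}=C_n\e .
\]
Hence $e^{-it\he}S^{-n}=S^{-n}e^{-it(\he+B_n)}$, and the last exponential is uniformly bounded for $0\le t\le\tau_*/\e$.

(ii) Let $f_\tau\in C^\infty_{\rm b}(\R^6)$ be a scalar solution of $\partial_\tau f_\tau+\{h_0,f_\tau\}=0$. Then
\begin{equation}\label{egorov}
\Big(\Op(\partial_\tau f_\tau)+\frac i\e[\he,\Op(f_\tau)]\Big)\Psi_\tau
=\Big(\Op\{E_\ka-E+\e h,f_\tau\}-\xi\cdot\Op\{v,f_\tau\}\Big)\Psi_\tau+O_*(\e^2).
\end{equation}
By (i) the right side is $O_*(\mu)$. Also $[\Op(f_0),\Op(\Gamma)]=O_*(\e)$. Therefore
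\[
\|\Op(f_\tau)\Psi_\tau\|\le\|\Op(f_0)u^\e\|+O_*(\mu).
\]
If $f_\tau(z_\tau)=0$, then $f_0(z_0)=0$ and the first term is $O(\e^{1/2})$. If $f_\tau$ vanishes near $z_\tau$, the first term is $O(\e^\infty)$. This proves (ii) for scalar symbols independent of $\e$.

In general let $\eta_0(z)$ be a cutoff equal to one near $z_\tau$. By Taylor's formula $m-m(z_\tau)=\sum_am_af^a$, where $m_a=O_*(1)$ and the $f^a$ are $1-\eta_0$ and the components of $(z-z_\tau)\eta_0$. If $m$ vanishes near $z_\tau$, we can choose $\eta_0$ so that $m=m(1-\eta_0)$. Now use $\Op(m_af^a)=\Op(m_a)\Op(f^a)+O_*(\e)$.

(iii) Let $\dot N_\tau=-i[h_1(z_\tau),N_\tau]$. Then $(\chi_\tau,N_\tau\chi_\tau)$ is constant. By (ii),
\[
\tfrac d{d\tau}\langle N_\tau\rangle_\tau=\langle i[\Op(h)-h_1(z_\tau),N_\tau]\rangle_\tau=O_*(\e^\nu)\|N_0\|.\qedhere
\]
\end{proof}

\begin{proposition}\label{approx}
One has $\psi_\tau=\Op(X)\Psi_\tau+O_*(\e^\nu)$. If $\ax$ and $\nabla\px$ vanish near $q_0$, the error is $O_*(\e^{1/2+\nu})$.
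\end{proposition}

\begin{proof}
By Lemmas \ref{inter} and \ref{packet}, $(H^\e I-I\he)\Psi_\tau=O_*(\mu^2)$ and $(I-\Op(X))\Psi_\tau=O_*(\mu)$. Since $\mu\le\mu^2/\e=\e^{1/2+\nu}$, Duhamel's formula gives
\[
e^{-i\tau H^\e/\e}\Op(X)\Psi_0=\Op(X)\Psi_\tau+O_*(\e^{1/2+\nu}).
\]
By Proposition \ref{spec}(iii), $\psi_0-\Op(X)\Psi_0=\Op(m)\Psi_0+O_*(\ka)$, where
\[
m(q,p)=(\tilde\zeta J)(p+\ax(q))-X(q,p).
\]
As $\ax(q_0)=0$, we have $m(z_0)=O_*(\e^\nu)$. For a field-free start $m$ vanishes near $z_0$. Lemma \ref{packet}(ii) completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

The limits exist by Proposition \ref{spec}(iv). By Proposition \ref{approx} and Lemma \ref{packet}(ii), $\psi_\tau=J(p_\tau)\Psi_\tau+O_*(\e^\nu)$. Lemma \ref{packet}(iii) then gives
\[
(\psi_\tau,\sigma\psi_\tau)=\langle\mathsf S(p_\tau)\rangle_\tau+O_*(\e^\nu)=(\chi_\tau,\mathsf S(p_\tau)\chi_\tau)+O_*(\e^\nu).
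\]
Since $\nu>1/15$, the estimate follows.

The energies $E_\ka$ are rotation invariant, so $\nabla E_\ka(0)=0$ and $\nabla^2E(0)$ is scalar. At $p=0$ the coherent vectors in the definition of $J_\ka$ equal the vacuum. Hence $J_\ka(0)$ intertwines the rotations of $\C^2$ with those of $\mathcal H_\ka$. It follows that $\mathsf S(0)$ and $\mathsf M(0)$ are vector operators on $\C^2$, and so are multiples of $\sigma$. The convergence as $\ka\to0$ is uniform in $e$, and at fixed $\ka$ all quantities are continuous at $e=0$. Therefore $(m_{\rm eff},Z,g)\to(1,1,2)$ as $e\to0$. After decreasing $e_0$, the three numbers are finite and positive.\qed

\section{Radiation reaction}

In this section $\ax$ and $\nabla\px$ vanish near $q_0$. We write $v_\tau=v(p_\tau)$, which is constant near $\tau=0$. All $k$-integrals are over $|k|<\ka$.

\subsection{Momentum of the soft field}

\begin{lemma}\label{soft}
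$\displaystyle\langle\xi\rangle_\tau=-\nabla\Sigma_0^\ka(v_\tau)-\e\int_0^\tau\fld(z_s)\,ds+O_*(\e^{1+\nu})$.
\end{lemma}

\begin{proof}
\emph{Step 1: the classical field.} Let $\alpha(\tau,k)$ solve Maxwell's equations in the comoving frame,
\[
i\e\dot\alpha=(|k|-v_\tau\cdot k)\alpha-e\,v_\tau\cdot\rho,\qquad\alpha(0)=\alpha_{v_0}.
\]
Write $\alpha=\alpha_{v_\tau}+b$ and $n=k/|k|$, and put
\[
d=1-n\cdot v,\qquad Y=\frac{v-(n\cdot v)n}d,\qquad\text{so that}\quad\alpha_v=\frac{e\vp(k)}{\sqrt2\,|k|^{3/2}}\,e_j(k)\cdot Y .
\]
Fix $\tau$ and $n$. For $0\le s\le\tau$ let $x=\int_s^\tau d(v_{s'})\,ds'$, and let $y(x)$ be the value of $\dot Y/d$ at time $s$. Extended by zero, $y$ is smooth on $[0,\infty)$ and compactly supported, uniformly in $\tau$ and $n$. Since $i\e\dot b=|k|d\,b-i\e\,\partial_\tau\alpha_{v_\tau}$, we find
\begin{equation}\label{b}
b=-\frac{e\vp(k)}{\sqrt2\,|k|^{3/2}}\,e_j(k)\cdot\hat y(|k|/\e),\qquad\hat y(\lambda)=\int_0^\infty e^{-i\lambda x}y(x)\,dx .
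\end{equation}
Here $|\hat y(\lambda)|\le C/(1+\lambda)$. In particular $|\alpha|\le C|k|^{-3/2}$.

\emph{Step 2: comparison with the quantized field.} Put $c(k)=a(k)-\alpha(\tau,k)$ and
\[
\mathcal E(\tau)=\int|k|\,\|c(k)\Psi_\tau\|^2dk=\big\langle\hs-\Phi(|k|\alpha)\big\rangle_\tau+\int|k||\alpha|^2dk .
\]
This is finite although $\alpha$ need not be square integrable, and by Lemma \ref{packet}(i) we may differentiate it. With $\hat v=\Op(v)$,
\[
\e\,\partial_\tau c+i[\he,c]=-i(|k|-\hat v\cdot k)\,c+i(k\alpha+e\rho)\cdot(\hat v-v_\tau).
\]
The first term does not contribute to $\dot{\mathcal E}$, because $\hat v$ is self-adjoint. We have $|k\alpha+e\rho|\le C|k|^{-1/2}$. So Schwarz's inequality and Lemma \ref{packet}(ii) give
\[
\e\,\dot{\mathcal E}\le C\ka^{3/2}\mathcal E^{1/2}\|(\hat v-v_\tau)\Psi_\tau\|\le\mathcal E^{1/2}O_*(\ka^{3/2}\e^{1/2}).
\]
Initially $\mathcal E(0)\le C(\ka\e+\e^2)$. The two terms come from the momentum spread of $u^\e$ and from the modes $|k|<\e^2$. Hence $\mathcal E=O_*(\mu\e)$. Substituting $a=c+\alpha$ in $\xi$, we obtain
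\[
\Big|\langle\xi\rangle_\tau-\int\big(k|\alpha|^2+2e\rho\re\alpha\big)dk\Big|\le\mathcal E+C\ka^{1/2}\mathcal E^{1/2}=O_*(\mu\e^{1/2}).
\]
Note that $\mu\e^{1/2}\le\e^{1+\nu}$.

\emph{Step 3: evaluation.} From \eqref{cloud},
\[
\nabla\Sigma_0^\ka=-\int(k\alpha_v^2+2e\rho\,\alpha_v)\,dk,\qquad k\alpha_v+e\rho=|k|\,d\,\nabla_v\alpha_v .
\]
The classical integral in Step 2 therefore equals
\begin{equation}\label{three}
-\nabla\Sigma_0^\ka(v_\tau)+\int k|b|^2dk+2\re\int|k|\,d\,(\nabla_v\alpha_v)\,b\,dk .
\end{equation}
Insert \eqref{b} and put $|k|=\e\lambda$, so that $\lambda<\Lambda=\e^{-\nu}$. Replacing $\vp^2$ by $(2\pi)^{-3}$ costs $O_*(\e\ka)$. By Plancherel's theorem and Dirichlet's integral,
\[
\int_0^\Lambda|\hat y|^2d\lambda=\pi\int_0^\tau\frac{|\dot Y|^2}d\,ds+O(\Lambda^{-1}),\qquad
\re\int_0^\Lambda\hat y\,d\lambda=\frac\pi2\,y(0)+O(\Lambda^{-1}).
\]
Up to $O_*(\e^{1+\nu})$, the $i$-th component of the last two terms in \eqref{three} is thus
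\begin{equation}\label{two}
\frac{\e e^2}{16\pi^2}\Big\{\int_0^\tau ds\int_{S^2}n_i\,\frac{|\dot Y|^2}d\,dn-\int_{S^2}\frac{\partial Y}{\partial v_i}\cdot\dot Y\,dn\Big\}.
\end{equation}
Now $|\dot Y|=|n\wedge((n-v)\wedge\dot v)|/d^2$. The angular integrals in Li\'enard's formula for the radiated energy and momentum \cite[\S73]{LL} are
\[
\int_{S^2}(1,n)\,\frac{|\dot Y|^2}d\,dn=\frac{8\pi}3\,\big(\gamma^4\dot v^2+\gamma^6(v\cdot\dot v)^2\big)\,(1,v).
\]
This evaluates the first term of \eqref{two}. Taking the scalar product with $(1,-v)$ gives
\[
\int_{S^2}|\dot Y|^2dn=\frac{8\pi}3\big(\gamma^2\dot v^2+\gamma^4(v\cdot\dot v)^2\big).
\]
Both sides are quadratic forms in $\dot v$. Differentiating in $\dot v_i$ evaluates the second term. So \eqref{two} is the $i$-th component of
\[
\frac{\e e^2}{6\pi}\Big\{\int_0^\tau\big(\gamma^4\dot v^2+\gamma^6(v\cdot\dot v)^2\big)v\,ds-\big(\gamma^2\dot v+\gamma^4(v\cdot\dot v)v\big)\Big\}.
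\]
Since $\dot v_0=0$, this equals $-\e\int_0^\tau\fld(z_s)\,ds$ by \eqref{LD}.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

Fix $\tau$. We may assume that $f$ is real and, after subtracting a constant, that $f(q_\tau)=0$. By Lemma \ref{packet}(ii), $f\Psi_\tau$ and $f\Op(X)\Psi_\tau$ are then $O_*(\e^{1/2})$. With Proposition \ref{approx} this gives
\[
(\psi_\tau,f\psi_\tau)=\big(\Op(X)\Psi_\tau,f\Op(X)\Psi_\tau\big)+O_*(\e^{1+\nu}).
\]
By \eqref{weyl} and Lemma \ref{packet}(ii),
\[
f\Op(X)=\Op(X)f+i\e\Op(\nabla f\cdot\nabla_pX)+O_*(\e^2),\qquad\Op(X)^*\Op(X)\Psi_\tau=\Psi_\tau+O_*(\mu).
\]
Near $z_\tau$ we have $iX^*\nabla_pX=\mathsf C+O_*(\e^\nu)$. Lemma \ref{packet} therefore yields
\begin{equation}\label{back}
(\psi_\tau,f\psi_\tau)=\langle f\rangle_\tau+\e\nabla f(q_\tau)\cdot(\chi_\tau,\mathsf C(p_\tau)\chi_\tau)+O_*(\e^{1+\nu}).
\end{equation}

Let $f_s$, $0\le s\le\tau$, solve $\partial_sf_s+\{h_0,f_s\}=0$ with $f_\tau(q,p)=f(q)$. Take the scalar product of \eqref{egorov} with $\Psi_s$. By Lemma \ref{packet}(i) and (ii), each symbol may be replaced by its value at $z_s$, with error $O_*(\mu\e^{1/2})$. By Proposition \ref{spec}(i), at $z_s$,
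\[
\{E_\ka-E,f_s\}=-\nabla\Sigma_0^\ka(v_s)\cdot\{v,f_s\}+O_*(\ka^2).
\]
This cancels the contribution of the term of order $\ka$ in Lemma \ref{soft}. What remains is
\[
\frac d{ds}\langle\Op(f_s)\rangle_s=\e\big(\chi_s,\{h_1,f_s\}(z_s)\chi_s\big)+\e\,\{v,f_s\}(z_s)\cdot\int_0^s\fld(z_{s'})\,ds'+O_*(\e^{1+\nu}).
\]
We have $v=\{h_0,q\}$ and $\{q,f_s\}=-\nabla_pf_s$. So the Jacobi identity gives
\[
\{v,f_s\}(z_s)=-\frac d{ds}\big(\nabla_pf_s(z_s)\big).
\]
We integrate the last term by parts. There is no boundary term, because $\nabla_pf_\tau=0$.

At $s=0$ we use \eqref{weyl} in the form
\[
\Op(\Gamma)^*\Op(f_0)\Op(\Gamma)=\zeta(\hat p)^2\Op(f_0)-i\e\Op(\Gamma^*\{f_0,\Gamma\})+O_*(\e^2).
\]
By \eqref{real} the symbol $\Gamma^*\{f_0,\Gamma\}$ vanishes near $z_0$. Since $\ax$ vanishes near $q_0$, it follows that $\langle\Op(f_0)\rangle_0=\int_{\mathcal U}f_0\,w^\e dz+O_*(\e^2)$. Together with \eqref{back} we arrive at
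\begin{equation}\label{pol}
\begin{split}
(\psi_\tau,f\psi_\tau)={}&\int_{\mathcal U}f_0\,w^\e dz+\e\int_0^\tau(\fld\cdot\nabla_pf_s)(z_s)\,ds\\
&+\e\int_0^\tau\big(\chi_s,\{h_1,f_s\}(z_s)\chi_s\big)ds+\e\nabla f(q_\tau)\cdot(\chi_\tau,\mathsf C(p_\tau)\chi_\tau)+O_*(\e^{1+\nu}).
\end{split}
\end{equation}
The two terms in the second line are the Stern--Gerlach and Berry corrections for a polarized electron. The solutions of \eqref{BMT} starting from $\uparrow$ and $\downarrow$ stay orthonormal, and $h_1$ and $\mathsf C$ are traceless. Hence both terms drop out of the sum over $\chi$.

Finally, let $z^\e_s(z)$ be the solution of \eqref{LL} starting at $z\in\mathcal U$. For small $\mathcal U$ and $\e$ it stays in $|p|<p_1$. Differentiating $f_s(z_s^\e(z))$ gives
\[
f(q^\e_\tau(z))=f_0(z)+\e\int_0^\tau(\fld\cdot\nabla_pf_s)(z^\e_s(z))\,ds .
\]
By Gronwall's inequality, $|z^\e_s(z)-z_s|\le C(|z-z_0|+\e)$. Integrating against $w^\e$ therefore reproduces the first line of \eqref{pol} up to $O(\e^{3/2})$. Since $1+\nu>16/15$, the theorem follows.\qed

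\end{document}
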